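# The homeomorphism problem for 3-dimensional complexes is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Homeomorphism of finite simplicial complexes is decidable in dimension at most 2 and, by Markov's theorem of 1958, undecidable in dimension at least 4. We show that it is undecidable in dimension 3. There is a fixed contractible 3-complex that no algorithm can recognize. There is also an unrecognizable 3-complex whose only singularities are closed surfaces along which three sheets meet. The proof uses three-dimensional progressive diagrams with branched slices.

## 1. Introduction

The *homeomorphism problem in dimension n* asks for an algorithm that decides whether two finite simplicial complexes of dimension at most $n$ are homeomorphic.

### Previous results

* **Dimension at most 2.** Whittlesey [Wh] classified finite 2-complexes. Ó Dúnlaing, Watt and Wilkins [OWW] showed that their homeomorphism problem is equivalent to graph isomorphism. In particular it is decidable.
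* **Dimension at least 4.** Markov [Ma] proved undecidability, already for closed manifolds. Recent work has made the examples smaller. Kegel, Li and Ren [KLR] showed that $\#_7(S^2\times S^2)$ is topologically unrecognizable, and [FHK] reports that Ren has lowered 7 to 2. All these examples have dimension at least 4.
* **Dimension 3.** For compact orientable 3-*manifolds* the problem is decidable, as a consequence of geometrization; see [Ku] and [La, Theorem 3.1]. Brown [Br] proved that homeomorphic finite complexes of dimension at most 3 are PL homeomorphic.

To our knowledge, the case of general 3-complexes has remained open. We settle it.

### New results

Let $Y$ be the union of three rays with a common endpoint. A *tripod space* is a compact polyhedron in which every point has an open neighbourhood PL homeomorphic to $\mathbb R^3$ or $\mathbb R^2\times Y$. Its *singular set*, the set of non-manifold points, is a closed surface. With two rays in place of three, this would be the definition of a closed 3-manifold.

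We write $1$ for the empty word.

**Theorem 1.** *Let $Q$ be a finitely presented group. From a word $w$ in its generators and their inverses one can compute finite 3-dimensional simplicial complexes $K_w$ and $Z_w$ with the following properties.*

1. *$K_w$ is contractible, and $Z_w$ is a connected tripod space.*
2. *If $w=1$ in $Q$, then $K_w$ is PL homeomorphic to $K_1$, and $Z_w$ is PL homeomorphic to $Z_1$.*
3. *If $w\ne1$ in $Q$, then $K_w$ is not homeomorphic to $K_1$, and $Z_w$ is not homeomorphic to $Z_1$.*

**Corollary 2.**

1. *The homeomorphism problem in dimension $n$ is decidable if and only if $n\le2$. In dimension 3 it is many-one equivalent to the halting problem.*
2. *There is a contractible 3-complex $K$ such that no algorithm decides whether a given contractible 3-complex is homeomorphic to $K$. There is a tripod space $Z$ such that no algorithm decides whether a given tripod space is homeomorphic to $Z$. The same holds for PL homeomorphism.*
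3. *The number of stellar moves needed to connect two triangulations of $K$, or of $Z$, is not bounded by any computable function of their sizes.*

### Method and credit

Realizing a group with unsolvable word problem is not enough, since 2-complexes already do that. The difficulty is to turn an equation $w=1$ into a homeomorphism. Markov's proof uses the fact that homotopic loops in a 4-manifold are isotopic. In dimension 3 this fails because of knotting.

Our substitute uses progressive lines, as in the diagram calculus of Barrett, Meusburger and Schaumann [BMS, §2], which extends that of Joyal and Street [JS]. They consider stratified cubes whose strata are *progressive*; in particular, all lines are monotone in the height coordinate. They label the strata with algebraic data and evaluate a diagram by projecting it down to the height axis and composing. Geometric moves, such as sliding a line past a vertex, become algebraic identities.

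Our diagrams are similar but have one new kind of level, at which the slice changes by a branched double cover. For a single progressive line moving in a fixed diagram, an analogous evaluation can then take values in any prescribed finitely presented group. We prove that it is a *complete* invariant of the line (Proposition 6).

The algebra behind this is Mihailova's fibre product [Mi], and the homeomorphisms are built from point pushes in the sense of Birman [Bi]. That branch points allow 3-dimensional spaces to have arbitrary fundamental groups is known from work of Aitchison and of Panov and Petrunin [PP]. These sources supply ideas only. The proof of Theorem 1 uses just elementary PL topology [RS] and van Kampen's theorem.

Paths are composed from left to right.

## 2. A branched diagram

Write
$$Q=\langle x_1,\dots,x_m\mid r_1,\dots,r_s\rangle .$$
We may assume that $s\ge1$ and that every $r_j$ is a nonempty positive word. To arrange this, add for each generator $x$ a generator $\bar x$ and the relator $x\bar x$, and replace $x^{-1}$ by $\bar x$ in the old relators.

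Let $\ell$ be the total length of the relators. Fix $k\ge1$ with $d:=2^k>\ell$.

### The slices

Let $D=[-1,1]^2$, with centre $o$. Let $\gamma:\mathbb R/\mathbb Z\to\partial D$ run counterclockwise at constant speed, starting at a corner. We use polar coordinates $\langle\rho,\theta\rangle=\rho\,\gamma(\theta)$. Define
$$f:D\to D,\qquad f\langle\rho,\theta\rangle=\langle\rho,2\theta\rangle .$$
This is a PL version of $z\mapsto z^2$. It is linear on each of the eight triangles $n/8\le\theta\le(n+1)/8$. It restricts to an orientation-preserving double covering of $D\setminus\{o\}$, and it fixes the ray $\theta=0$ pointwise. Put
$$p=\langle\tfrac14,0\rangle,\qquad q=\langle\tfrac78,0\rangle,\qquad U=\{\rho<\tfrac34\}.$$

Let $A_0=\{a_1,\dots,a_m\}$, where $a_e=\langle\frac12,\frac e{m+1}\rangle$. For $1\le i\le k$ let $A_i=f^{-1}(A_{i-1})$. Thus $A_k$ consists of the points
$$a_{e,n}=\Big\langle\tfrac12,\ \tfrac1d\big(n+\tfrac e{m+1}\big)\Big\rangle,\qquad 1\le e\le m,\quad 0\le n<d,$$
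and $f^k(a_{e,n})=a_e$.

Spell out the concatenation of the relators as
$$r_1r_2\cdots r_s=x_{e(1)}x_{e(2)}\cdots x_{e(\ell)},$$
and put $b_n=a_{e(n),n}$ for $1\le n\le\ell$. If $r_j$ occupies positions $n,\dots,n'$, define the *comb* $c_j$ to be the union of:

* the radial segments from $\rho=\frac13$ out to each of $b_n,\dots,b_{n'}$;
* the arc of $\{\rho=\frac13\}$ running counterclockwise from the first of these segments to the last.

The combs are disjoint trees. Their union $c$ lies in the sector $1/d<\theta<1$, and $c\cap A_k=\{b_1,\dots,b_\ell\}$. Put $A_{k+1}=A_k\setminus c$.

### The groups of the slices

Define
$$G_i=\pi_1(U\setminus A_i,p)\quad(0\le i\le k+1),\qquad P=\pi_1(U\setminus(A_k\cup c),p).$$
The map $f$ and the inclusions induce homomorphisms
$$G_0\xleftarrow{f_*}G_1\xleftarrow{f_*}\cdots\xleftarrow{f_*}G_k\xleftarrow{\ \alpha\ }P\xrightarrow{\ \beta\ }G_{k+1}.$$
Let $\varphi=f_*^k\circ\alpha:P\to G_0$.

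For $a\in A_i$, let $x_a$ be the following loop. It runs from $p$ inside $\{\rho\le\frac14\}$ to the ray through $a$, goes out along that ray, encircles $a$ closely counterclockwise, and returns the same way. These loops form a free basis of $G_i$. For $1\le i\le k$ we have $f_*(x_a)=x_{f(a)}$. We identify $x_{a_e}$ with $x_e$, and write $\varepsilon_0:G_0\to Q$ for the quotient map.

**Lemma 3.** *The maps $\varphi$ and $\beta$ are surjective, and $\varphi(\ker\beta)=\ker\varepsilon_0$.*

*Proof.* The loops $x_{a_{e,0}}$ avoid $c$. They therefore define elements of $P$, which $\varphi$ sends to the $x_e$. So $\varphi$ is surjective.

The surface $U\setminus A_{k+1}$ is obtained from $U\setminus(A_k\cup c)$ by filling in the trees $c_j$. Hence $\beta$ is surjective, and its kernel is normally generated by elements $y_j$, where $y_j$ runs counterclockwise around the boundary of a thin neighbourhood of $c_j$.

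That boundary passes around $b_n,\dots,b_{n'}$ in this order. Otherwise it stays in the disc $\{\rho<\frac12\}$, which contains no point of $A_k$. So $\alpha(y_j)$ is conjugate to $x_{b_n}\cdots x_{b_{n'}}$, and $\varphi(y_j)$ is conjugate to $r_j$. Since $\varphi$ is surjective, it maps the normal closure of the $y_j$ onto the normal closure of the $r_j$. ∎

Define homomorphisms $\varepsilon_i:G_i\to Q$ by $\varepsilon_i=\varepsilon_0\circ f_*^i$ for $i\le k$, and by $\varepsilon_{k+1}\circ\beta=\varepsilon_0\circ\varphi$. The last of these is well defined by Lemma 3.

### The space $X$ and the graph $\Gamma$

Take *slabs* $D\times J_i$ for $0\le i\le k$, where
$$J_0=[-2,1],\qquad J_i=[i,i+1]\quad(0<i<k),\qquad J_k=[k,k+3].$$
For $1\le i\le k$, identify the point $(z,i)$ of slab $i$ with the point $(f(z),i)$ of slab $i-1$. Call the result $X$. The second coordinate defines a height function $h:X\to[-2,k+3]$.

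In slab $i$, divide $D$ into the $2^{i+2}$ triangles $n/2^{i+2}\le\theta\le(n+1)/2^{i+2}$. The map $f$ takes each of these by a linear isomorphism onto a triangle for slab $i-1$. So $X$ is a finite complex of rational prisms glued by affine isomorphisms of faces. In particular it is a compact polyhedron.

Moving points vertically downwards, and applying $f$ on passing to the next slab, deformation retracts $X$ onto $D\times\{-2\}$. Hence $X$ is contractible.

Let $\Gamma\subset X$ be the finite graph made up of the sets $A_i\times J_i$ in slab $i$ for $i<k$, together with
$$\big(A_k\times[k,k+1]\big)\ \cup\ \big(c\times\{k+1\}\big)\ \cup\ \big(A_{k+1}\times[k+1,k+3]\big)$$
in slab $k$. Thus $m$ strands start at the bottom and double at each of the heights $1,\dots,k$. At height $k+1$ the strands that spell a relator end on a comb, and the other strands continue to the top. The combs play the role of the vertices of a diagram in [BMS].

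Every component of $\Gamma$ contains a point of $A_0\times\{-2\}$, and these points have valence one. So **no component of $\Gamma$ is a circle.**

Let $C\subset X$ be the union of $\Gamma$, the branch points $(o,i)$ for $1\le i\le k$, the sides $\partial D\times J_i$, and the bottom and top discs of $X$. Put $\Omega=X\setminus C$. This space is connected. At heights $1,\dots,k$ it is locally $\mathbb R^2\times Y$, with one sheet below and two above. At all other heights it is locally $\mathbb R^3$.

## 3. Progressive lines and their evaluation

A *progressive line* $\lambda$ is a sequence of PL loops
$$\lambda_i:[i,i+1]\to U\setminus A_i\qquad(0\le i\le k+1),$$
each equal to $p$ near both endpoints. Draw the graph of $\lambda_i$ in slab $\min(i,k)$. Since $f(p)=p$, these graphs join to form an embedded arc in $\Omega$ from $(p,0)$ to $(p,k+2)$. We identify $\lambda$ with this arc.

The *label* of $\lambda$ is $(g_0,\dots,g_{k+1})$, where $g_i=[\lambda_i]\in G_i$. Every tuple occurs as a label. The *evaluation* of $\lambda$ is
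$$\operatorname{ev}(\lambda)=\varepsilon_0(g_0)\,\varepsilon_1(g_1)\cdots\varepsilon_{k+1}(g_{k+1})\in Q.$$

Since $f$ fixes the segment $[p,q]$ pointwise, there is an embedded rectangle
$$\Delta=[p,q]\times[0,k+2]\subset\Omega .$$
One of its sides is the vertical line over $p$. Let $\kappa$ be the union of the other three sides. The *closure* $\lambda\cup\kappa$ is a PL circle in $\Omega$.

Let $W$ be the set of points of $\Omega$ that lie over $U$ and have height in $(0,k+2)$. A PL homeomorphism of $X$ is *admissible* if it is the identity outside a compact subset of $W$. Admissible homeomorphisms form a group. They fix $\Gamma$, $\kappa$ and $\{h\le0\}$ pointwise. Two progressive lines are *equivalent* if an admissible homeomorphism takes one onto the other.

We need two standard facts about moving a point.

**Lemma 4.** *Let $S$ be an open subset of the interior of $D$.*

*(a) For every PL path $\mu:[0,1]\to S$ there is a PL isotopy $(\psi_t)$ of $D$, supported in a compact subset of $S$, with $\psi_0=\mathrm{id}$ and $\psi_t(\mu(0))=\mu(t)$.*

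*(b) Let $\mu,\mu':[a,b]\to S$ be PL paths that are homotopic relative to their endpoints. Then some PL homeomorphism of $D\times[a,b]$ takes the graph of $\mu$ to the graph of $\mu'$, and is the identity on $D\times\{a,b\}$ and outside a compact subset of $S\times[a,b]$.*

*Proof.* (a) Subdivide $[0,1]$ so that on each piece $[t,t']$ the path is linear and lies in the interior of a square $B\subset S$. The box $B\times[t,t']$ is a cone over the union of its bottom and sides, with apex at any interior point of its top face. Extend the identity of the bottom and sides conically, sending the apex $(\mu(t),t')$ to the apex $(\mu(t'),t')$. This PL homeomorphism preserves height and takes the vertical segment over $\mu(t)$ to the graph of $\mu$. Extend it by the identity, and perform the resulting isotopies in succession.

(b) Sample a homotopy on a fine rectangular grid whose time coordinates $t_j$ include the breakpoints of both paths. This connects $\mu$ to $\mu'$ by a finite sequence of polygonal paths, each obtained from the preceding one by moving one interior vertex.

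By uniform continuity we may assume the following at each step: the old vertex, the new vertex and their two neighbours lie in the interior of a square $B\subset S$. Suppose the vertex at time $t_j$ moves. The box $B\times[t_{j-1},t_{j+1}]$ is a cone over its boundary, with apex at either the old or the new vertex of the graph. The conical extension of the identity takes the old graph to the new one. Extend these homeomorphisms by the identity and compose them. ∎

**Lemma 5.** *Progressive lines with the same label are equivalent. Moreover, the following changes of label preserve the equivalence class.*

* ***Sliding through a branched level.*** *For $1\le i\le k$ and $u\in G_i$, replace $(g_{i-1},g_i)$ by $(g_{i-1}f_*(u),\,u^{-1}g_i)$.*
* ***Sliding past the combs.*** *For $u\in P$, replace $(g_k,g_{k+1})$ by $(g_k\alpha(u),\,\beta(u)^{-1}g_{k+1})$.*

*Proof.* For the first statement, apply Lemma 4(b) with $S=U\setminus A_i$ on each interval $[i+\delta,i+1-\delta]$, for small $\delta>0$.

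Next let $1\le i\le k$ and $u\in G_i$. Represent $u$ by a PL loop $\mu$ in $U\setminus(A_i\cup\{o\})$. Lemma 4(a) gives an isotopy $\psi_t$, compactly supported in $U\setminus(A_{i-1}\cup\{o\})$, with $\psi_t(p)=f(\mu(t))$.

Lift this isotopy through the covering $f:D\setminus\{o\}\to D\setminus\{o\}$, starting at the identity. The lift is the identity outside the preimage of the support of $\psi$. It therefore extends over $o$ to a PL isotopy $\tilde\psi_t$ of $D$, compactly supported in $U\setminus(A_i\cup\{o\})$. By construction and by uniqueness of path lifting,
$$f\circ\tilde\psi_t=\psi_t\circ f,\qquad \tilde\psi_t(p)=\mu(t).$$

Let $\chi(t)$ equal $1$ for $|t-i|\le\frac14$, equal $0$ for $|t-i|\ge\frac12$, and be linear on the two remaining intervals. Define
$$H(z,t)=\begin{cases}(\psi_{\chi(t)}(z),\,t)&\text{in slab }i-1,\\ (\tilde\psi_{\chi(t)}(z),\,t)&\text{in slab }i,\end{cases}$$
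and let $H$ be the identity in the other slabs. The equation $f\tilde\psi_1=\psi_1f$ shows that $H$ and its inverse respect the gluing at height $i$. So $H$ is an admissible homeomorphism of $X$.

By the first statement, we may assume that our line is vertical over $p$ for $|t-i|\le\frac12$. Its image under $H$ traverses $f\circ\mu$ just below height $i$, and traverses $\mu$ backwards just above height $i$. It is a progressive line with the required label.

Finally let $u\in P$. Represent $u$ by a PL loop in $U\setminus(A_k\cup c)$, and let $\psi_t$ be given by Lemma 4(a) for this open set. Centre $\chi$ at $k+1$, and put $H(z,t)=(\psi_{\chi(t)}(z),t)$ in slab $k$. The same argument gives the second move. ∎

**Proposition 6.**

*(a) There is an isomorphism $\pi_1(X\setminus\Gamma,(p,0))\cong Q$ under which the closure of each progressive line $\lambda$ represents $\operatorname{ev}(\lambda)$.*

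*(b) Two progressive lines are equivalent if and only if they have the same evaluation.*

*Proof.* (a) We move base points along the vertical line over $p$. Replacing $U$ by $D$ does not change the groups $G_i$ and $P$.

Let $M=(D\setminus(A_k\cup c))\times(k,k+2)$, in slab $k$. Cover $X\setminus\Gamma$ by the open sets
$$O_-=M\cup(\{h<k+1\}\setminus\Gamma),\qquad O_+=M\cup(\{h>k+1\}\setminus\Gamma).$$
Their intersection is $M$, which is connected and has fundamental group $P$.

Moving downwards deformation retracts $O_-$ onto $(D\setminus A_0)\times\{-2\}$. This motion avoids $\Gamma$ because $A_i=f^{-1}(A_{i-1})$. Moving upwards deformation retracts $O_+$ onto $(D\setminus A_{k+1})\times\{k+3\}$. So $\pi_1O_-=G_0$ and $\pi_1O_+=G_{k+1}$, and the two inclusions of $M$ induce $\varphi$ and $\beta$. Van Kampen's theorem and Lemma 3 give
$$\pi_1(X\setminus\Gamma)=G_0/\varphi(\ker\beta)=Q.$$

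Under this identification, the inclusion of the slice at a height in $(i,i+1)$ induces $\varepsilon_i$. The graph of $\lambda_i$ is homotopic to the vertical segment over $p$ with the loop $\lambda_i$ inserted at such a height. The arc $\kappa$ is homotopic across $\Delta$ to the vertical line over $p$. Hence the closure represents $\operatorname{ev}(\lambda)$.

(b) An admissible homeomorphism fixes the slice at height $0$, and loops in that slice generate $\pi_1(X\setminus\Gamma)$. It therefore induces the identity on this group. By (a), equivalent lines have the same evaluation.

For the converse, consider any label. Since $\beta$ is surjective, a slide past the combs makes the last entry trivial. Slides through the levels $k,k-1,\dots,1$ then make $g_k,\dots,g_1$ trivial in turn. So every line is equivalent to one with a label $(g,1,\dots,1)$, and its evaluation is $\varepsilon_0(g)$.

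Suppose that $\varepsilon_0(g)=\varepsilon_0(g')$. By Lemma 3, $g'=g\,\varphi(u)$ for some $u\in P$ with $\beta(u)=1$. A slide past the combs, followed by slides through the levels $k,\dots,1$, gives
$$(g,1,\dots,1,1)\ \sim\ (g,1,\dots,\alpha(u),1)\ \sim\ (g\,\varphi(u),1,\dots,1,1).$$
The last label is $(g',1,\dots,1)$, as required. ∎

### The circle associated with a word

Fix polygonal loops in $U\setminus(A_0\cup\{o\})$, based at $p$ and with rational vertices, that represent $x_1,\dots,x_m$. Let $\Theta$ be the union of their images. It is a connected finite graph.

Given a word $w$, let $\mu_w:[0,1]\to\Theta$ traverse these loops as $w$ prescribes during $[\frac14,\frac34]$, with rational breakpoints, and stay at $p$ otherwise. Let $L_w$ be the closure of the progressive line with $\lambda_0=\mu_w$ and all other $\lambda_i$ constant. In particular $L_1=\partial\Delta$. Proposition 6 gives the following.

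**Corollary 7.** *If $w=1$ in $Q$, an admissible homeomorphism takes $L_w$ to $L_1$. If $w\ne1$ in $Q$, then $L_w$ is not null-homotopic in $X\setminus\Gamma$.*

The circle $L_w$ is a union of rational segments that can be computed from $w$. Subdividing a rational complex so that given rational segments form a subcomplex requires only rational linear algebra. Thus we can compute from $w$ a triangulation of $X$ in which $\Gamma$ and $L_w$ are subcomplexes.

## 4. Proof of Theorem 1 for $K_w$

We make $\Gamma$ and $L_w$ topologically visible by attaching a 2-dimensional fin along them:
$$K_w=\big(X\times\{0\}\big)\ \cup\ \big((\Gamma\cup L_w)\times[0,1]\big)\ \subset\ X\times[0,1].$$
A triangulation of $K_w$ is computable from $w$. We identify $X$ with $X\times\{0\}$. The space $K_w$ has dimension 3 and deformation retracts onto $X$, so it is contractible.

Suppose $w=1$ in $Q$, and take $H$ from Corollary 7. Then $H\times\mathrm{id}$ restricts to a PL homeomorphism $K_w\to K_1$.

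Conversely, let $\Phi:K_w\to K_1$ be any homeomorphism. In either space, $X$ is the closure of the set of points that have a neighbourhood homeomorphic to $\mathbb R^3$. Indeed, such points are dense in $X$, and the complement of $X$ is open and 2-dimensional. Hence $\Phi(X)=X$. Since
$$\Gamma\cup L_w=X\cap\overline{K_w\setminus X},$$
it follows that $\Phi(\Gamma\cup L_w)=\Gamma\cup L_1$.

No component of $\Gamma$ is a circle. Therefore $\Phi(L_w)=L_1$ and $\Phi(\Gamma)=\Gamma$. So $L_w$ bounds the disc $\Phi^{-1}(\Delta)$ in $X\setminus\Gamma$, and Corollary 7 gives $w=1$ in $Q$. ∎

This already proves that the homeomorphism problem in dimension 3 is undecidable.

## 5. Proof of Theorem 1 for $Z_w$

We now remove the fins, the boundary and the branch points, by doubling twice.

### Doubles

Let $(Z,B)$ be a compact polyhedral pair. Triangulate it and pass to the second barycentric subdivision. Let $N$ be the union of the closed simplices that meet $B$. Put $E=\overline{Z\setminus N}$ and $F=N\cap E$. We use the following standard facts about regular neighbourhoods in polyhedra [RS, Chapter 3].

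* **(R1)** $N$ deformation retracts onto $B$. The pair $(N\setminus B,F)$ is PL homeomorphic to $(F\times[0,1),F\times\{0\})$, and $F$ has a PL collar in $E$.
* **(R2)** The PL types of $(N,F)$ and $(E,F)$ depend only on the PL type of $(Z,B)$.

Define $\operatorname{Dbl}(Z,B)=E\cup_FE$, the union of two copies of $E$ along $F$. By (R2), its PL type depends only on that of $(Z,B)$.

By (R1), $F$ has a neighbourhood of the form $F\times\mathbb R$ both in $Z\setminus B$ and in the double. So if $Z\setminus B$ is everywhere locally $\mathbb R^3$ or $\mathbb R^2\times Y$, the double is a tripod space.

### Step 1: a tripod space containing all the $L_w$

The compact polyhedron
$$\Lambda=\Delta\cup(\Theta\times[-1,1])\subset\Omega$$
contains every $L_w$. Choose a rational triangulation of $X$ in which $C$ and $\Lambda$ are subcomplexes. Use it to form
$$X'=\operatorname{Dbl}(X,C)=E_0\cup_{F_0}E_0 .$$
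This is a connected tripod space, and $\Lambda\subset E_0\setminus F_0$.

Apply (R1) with a collar thin enough to miss $\Lambda$. It gives a PL homeomorphism $\Omega\to E_0\setminus F_0$ that is the identity near $\Lambda$. We use it to regard $\Omega$ as an open subset of $X'$.

The space $X'$ retracts onto $E_0$ by folding, and $E_0\setminus F_0\hookrightarrow E_0$ is a homotopy equivalence. Hence $\pi_1\Omega\to\pi_1X'$ is injective. Admissible homeomorphisms have compact support in $\Omega$, so they extend by the identity to $X'$.

### Step 2: a marker surface

Choose a rational PL handlebody $V\subset\Omega\cap\{h<0\}$ that contains $\Theta\times\{-1\}$ and lies in a small neighbourhood of it. We can make its genus $\nu$ as large as we like, by adding small loops to this graph before taking a regular neighbourhood. Choose $\nu$ so that no component of the singular set of $\operatorname{Dbl}(X',L_1)$ is an orientable surface of genus $\nu$.

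Put $T=\partial V$. Let $V'$ be a second copy of $V$, and set
$$X''=X'\cup_TV',\qquad \Pi=\pi_1X''.$$
Then $X''$ is a connected tripod space. Its singular set is that of $X'$ together with the new component $T$.

Since $X''$ retracts onto $X'$, the map $\pi_1\Omega\to\Pi$ is injective. Admissible homeomorphisms fix $V$ pointwise, so they extend by the identity to $X''$. None of these choices depends on $w$.

### Step 3: the spaces $Z_w$

Define
$$Z_w=\operatorname{Dbl}(X'',L_w),$$
using a triangulation in which $V$ and $V'$ are also subcomplexes. As in Section 3, it is computable from $w$. It is a tripod space.

If $w=1$ in $Q$, Corollary 7 shows that the pairs $(X'',L_w)$ and $(X'',L_1)$ are PL homeomorphic. Hence so are $Z_w$ and $Z_1$.

### Step 4: the fundamental group of $Z_w$

Let $N,E,F$ belong to the pair $(X'',L_w)$. The circle $L_w$ meets the singular set in the $2k$ points $(p,i)$ and $(q,i)$, for $1\le i\le k$. It is vertical near each of them. At such a point it passes from the lower sheet into one of the two upper sheets.

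The sheets used by $L_w$ form a 3-manifold along $L_w$, in which its regular neighbourhood is a disc bundle. At each of the $2k$ points, the third sheet contributes a half-ball attached along a fibre disc. By (R2), this describes $N$.

Accordingly, $F$ is a circle bundle over $L_w$ with discs attached along $2k\ge2$ of its fibres. These discs kill the class of the fibre. So $F$ is connected, and $\pi_1F\to\pi_1N\cong\mathbb Z$ is an isomorphism.

It follows that $E$ and $Z_w$ are connected. Van Kampen's theorem for $X''=E\cup_FN$ shows that $\pi_1E\to\Pi$ is an isomorphism. Let $\omega\in\Pi$ be the image of a generator of $\pi_1F$, chosen so that $\omega$ represents the free homotopy class of $L_w$. A second application of van Kampen's theorem gives
$$\pi_1Z_w=\Pi*_{\langle\omega\rangle}\Pi. \tag{1}$$
The two factors come from the two copies of $E$. Both embed in this amalgamated free product.

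### Step 5: distinguishing $Z_w$ from $Z_1$

The space $Z_w$ contains two copies $T_1,T_2$ of $T$, one in each copy of $E$. Consider the following property, which is symmetric in $T_1$ and $T_2$.

> $(*)$ Some loop in $T_1$ is not null-homotopic in $Z_w$ and is freely homotopic in $Z_w$ to a loop in $T_2$.

*The property fails for $Z_1$.* Here $\omega=1$, since $L_1$ bounds $\Delta$. So (1) is a free product. A nontrivial element of one free factor is never conjugate into the other.

*The property holds if $w\ne1$ in $Q$.* By Corollary 7, $L_w$ is not null-homotopic in $X\setminus\Gamma$, and hence not in $\Omega$. Since $\pi_1\Omega\to\Pi$ is injective, $\omega\ne1$.

Inside $\Lambda$, the circle $L_w$ is freely homotopic to the loop $\mu_w$ placed at height $-1$. That loop lies in the handlebody $V$, so it is freely homotopic to a loop $\tau$ in $T$. Thus $\tau$ represents the conjugacy class of $\omega$ in $\Pi\cong\pi_1E$. By (1), the copies of $\tau$ in $T_1$ and $T_2$ represent the same nontrivial conjugacy class of $\pi_1Z_w$. This proves $(*)$.

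Now suppose that $\Phi:Z_w\to Z_1$ is a homeomorphism. It preserves singular sets, because the local homology in degree 3 has rank 2 at singular points and rank 1 elsewhere. The surfaces $T_1,T_2\subset Z_w$ are singular components of genus $\nu$. By the choice of $\nu$, the only such components of $Z_1$ are its own two copies of $T$.

Hence $\Phi$ carries one pair of marker surfaces to the other, possibly exchanging them. So $(*)$ fails for $Z_w$, and $w=1$ in $Q$. This completes the proof of Theorem 1. ∎

## 6. Proof of Corollary 2

We use two further classical results.

* **Novikov–Boone** (see [Ro, Chapter 12], applied to a universal Turing machine). There is a finitely presented group $Q$ such that the halting problem many-one reduces to the word problem of $Q$.
* **Alexander–Newman** (see [Li]). Two finite complexes are PL homeomorphic if and only if they are related, up to isomorphism, by finitely many stellar moves, that is, stellar subdivisions and their inverses.

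Apply Theorem 1 to this group $Q$, and put $K=K_1$ and $Z=Z_1$. An algorithm recognizing either space, up to homeomorphism or up to PL homeomorphism, would solve the word problem of $Q$. This proves (2). It also gives a many-one reduction of the halting problem to the homeomorphism problem in dimension 3.

By the theorems of Brown and Alexander–Newman, two complexes of dimension at most 3 are homeomorphic exactly when they are related by stellar moves. So the homeomorphic pairs form a recursively enumerable set, which therefore many-one reduces to the halting problem. Together with [OWW], this proves (1).

For (3), suppose there were a computable bound. A finite complex admits only finitely many stellar moves up to isomorphism, and they can be listed. We could then recognize $K$, or $Z$, by trying all sequences of moves up to the bound. This contradicts (2). ∎

**Remark.** There is no conflict with decidability for 3-manifolds. By Lemma 4(a), $K_w$ is obtained from $K_1$ by cutting along one level and regluing by a point-pushing braid. The pieces do not depend on $w$. What is undecidable is whether a change of gluing can be absorbed by homeomorphisms of the pieces.
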